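\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\init}{in}
\DeclareMathOperator{\dv}{div}
\newcommand{\Def}[1]{\textbf{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\x}{\mathbf{x}}

\title{Lattice polytopes with the integer decomposition property and no small Gr\"obner basis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The toric ideal of a $d$-dimensional lattice polytope with the integer decomposition property is Cohen--Macaulay and is generated in degree at most $d+1$. Sturmfels asked whether each of these properties passes to at least one initial ideal. We answer both questions in the negative. For every $d\geq 5000$ we construct a $d$-dimensional polytope with the integer decomposition property such that every Gr\"obner basis of its toric ideal, for every term order, has an element of degree greater than $d^2/3600$. None of its initial ideals is Cohen--Macaulay. The main tool is a completion theorem: if some faces of a lattice polytope have the integer decomposition property, then they are also faces of a polytope which has that property and whose dimension is larger by at most one.
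\end{abstract}

\section{Introduction}

The linear relations among the lattice points of a polytope $Q$ are recorded by its toric ideal $I_Q$. When $Q$ has dimension $d$ and has the integer decomposition property (IDP), this ideal is well behaved. Its quotient ring is normal, hence Cohen--Macaulay by a theorem of Hochster~\cite{Hochster}, and it is generated in degree at most $d+1$ \cite[Theorem 13.14]{GBCP}. In computations and in integer programming one works with a Gr\"obner basis of $I_Q$, so one would like a term order that retains these two features. The following questions go back to Sturmfels~\cite{GBCP,Equations}; see also O'Shea and Thomas~\cite{OT}.

\begin{question}[Sturmfels]\label{q:degree}
If $Q$ is a $d$-dimensional polytope with IDP, does $I_Q$ have a Gr\"obner basis whose elements have degree at most $d+1$?
\end{question}

\begin{question}[Sturmfels]\label{q:CM}
Does every normal toric ideal have a Cohen--Macaulay initial ideal?
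\end{question}

Both answers are positive when $Q$ has a regular unimodular triangulation, and many families of this kind are collected in~\cite{HPPS}. Ohsugi and Hibi~\cite{OH} found a polytope with IDP and no such triangulation. O'Shea and Thomas~\cite{OT}, building on work of Ho\c{s}ten and Thomas~\cite{HT}, extended the positive answers to $\Delta$-normal configurations, which have a regular triangulation with normal cells. Dueck, Ho\c{s}ten and Sturmfels~\cite{DHS} settled codimension two, again positively. Recently De Loera, Ferroni, Morales and Rambau~\cite{DFMR} found matroid polytopes with no quadratic Gr\"obner basis, which rules out degree $2$ but not degree $d+1$. To our knowledge both questions have remained open.

Our construction loosely resembles the proof by Bayer, Goeckner, Hong, McAllister, Olsen, Pinckney, Vega and Yip~\cite{Bayer} that Newton polytopes of symmetric Grothendieck polynomials have IDP. These polytopes are convex hulls of parallel layers. A lattice point of a dilate is represented by a tableau of an inflated shape, and the columns of the tableau are dealt out among the summands so that each summand stays inside the polytope. To build our polytopes, we inflate one layer, leave another as it is, and deal out the vertices of the small layer as if they were columns. The result has IDP although some of its faces have been prescribed in advance.

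This paper has two main results. The first is the completion theorem just described (Theorem~\ref{thm:completion}). The second is that, for each $m\geq2$, there is a polytope with IDP of dimension at most $59m+83$ for which every initial ideal has a minimal generator of degree $m^2+3m+3$ (Theorem~\ref{thm:main}). Thus the answer to Question~\ref{q:degree} is no, and it remains no if $d+1$ is replaced by any function that is $o(d^2)$. The same polytopes give a negative answer to Question~\ref{q:CM} (Corollary~\ref{cor:CM}).

\section{Background}

We fix notation for lattice polytopes and recall the facts about toric ideals that we need. A general reference is~\cite{GBCP}.

\subsection{Lattice polytopes}

A \Def{lattice polytope} $Q\subset\R^D$ is the convex hull of a finite subset of $\Z^D$. It has the \Def{integer decomposition property} if, for all $k\geq1$, each point of $kQ\cap\Z^D$ is a sum of $k$ points of $Q\cap\Z^D$. The \Def{lattice pyramid} over $Q$ is the convex hull of $Q\times\{0\}$ and $(0,\dots,0,1)$ in $\R^{D+1}$. It has $Q$ as a facet, and it has IDP if $Q$ does.

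We write $\deg x$ for the first coordinate of $x\in\R^D$. A subgroup of $\Z^D$ is \Def{saturated} if it contains all lattice points of its real span. For a finite set $\Gamma$, we regard the elements of $\Gamma$ as the standard basis of $\Z^\Gamma$, and we identify a subset of $\Gamma$ with the sum of its elements. Functions on $\Gamma$ are extended linearly.

\subsection{Toric ideals and term orders}

Let $\Bbbk$ be any field, let $\mathcal A=Q\cap\Z^D$, and let $S=\Bbbk[x_a\mid a\in\mathcal A]$. The \Def{fiber} of a monomial $\x^u$ consists of the monomials $\x^v$ of the same degree with $\sum u_aa=\sum v_aa$. The \Def{toric ideal} $I_Q\subset S$ is spanned by the differences of monomials in a common fiber.

A term order $\prec$ on $S$ extends to a translation-invariant total order on $\Z^{\mathcal A}$, in which $u-v\succ0$ exactly when $\x^u\succ\x^v$. A monomial lies outside the \Def{initial ideal} $\init_\prec(I_Q)$ if and only if it is the smallest member of its fiber. Each minimal generator of $\init_\prec(I_Q)$ is the leading monomial of an element of every Gr\"obner basis for $\prec$.

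Suppose that all variables of a monomial correspond to points of a face $F$ of $Q$. Applying a functional that exposes $F$ shows that the same is true for every monomial in its fiber. Hence these fibers depend only on $F$. This is the principle behind the combinatorial pure subrings of Ohsugi, Herzog and Hibi~\cite{OHH}.

\section{The Integer Decomposition Property}

In this section we prove the completion theorem, and then describe the faces to which it will be applied.

\subsection{Polytopes with prescribed faces}

The next fact is classical~\cite{BGT,EW}. We include the proof because the same way of dealing out vertices is used right afterwards.

\begin{proposition}\label{prop:dilate}
If $B_0\subset\R^D$ is a lattice polytope, then $DB_0$ has IDP.
\end{proposition}

\begin{proof}
Let $x$ be a lattice point of $kDB_0$. By Carath\'eodory's theorem, $x=\sum\lambda_vv$, where $v$ runs over at most $D+1$ vertices of $B_0$, $\lambda_v\geq0$, and $\sum\lambda_v=kD$. List $\lfloor\lambda_v\rfloor$ copies of each $v$, and let $b$ be $x$ minus the sum of the list. Then $b$ is a lattice point of $tB_0$, where $t=\sum(\lambda_v-\lfloor\lambda_v\rfloor)$ is an integer with $t\leq D$. The list has $kD-t$ entries. Give $b$ and $D-t$ entries to the first summand, and deal the remaining entries in turn to the other $k-1$ summands. Each summand is a lattice point of $DB_0$.
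\end{proof}

Now let $P\subset\R^D$ be a lattice polytope in the hyperplane $\deg=1$, and let $F_1,\dots,F_N$ be nonempty faces of $P$ that have IDP. We do not assume that $P$ has IDP. Choose integer linear functionals $\ell_i$ that are nonnegative on $P$ and satisfy $F_i=P\cap\{\ell_i=0\}$. Let $C$ be the cone generated by $P$, and put
\[
c=N+D,\qquad \mu(x)=\min_i\ell_i(x),\qquad g(x)=\max\{0,\ \deg x-c\,\mu(x)\}.
\]
The set $C'=\{x\in C\mid \deg x\leq c\,\mu(x)\}$ is a rational polyhedral cone.

\begin{lemma}\label{lem:deal}
Every lattice point $x\in C$ is the sum of a lattice point of $C'$ and $g(x)$ lattice points of one of the faces $F_i$.
\end{lemma}

\begin{proof}
If $g(x)=0$, then $x\in C'$. So assume $\deg x>c\mu$, where $\mu=\mu(x)=\ell_i(x)$. If $\mu=0$, then $x\in g(x)F_i$, and the claim holds because $F_i$ has IDP and $0\in C'$.

Let $\mu\geq1$. As in the previous proof, write $x$ as the sum of a list of vertices of $P$ and a lattice point $b\in C$ with $\deg b\leq D$. Mark the entries of the list that do not lie in $F_i$. Each contributes at least $1$ to $\ell_i(x)$, so there are at most $\mu$ of them. For each $j\neq i$ we have $\ell_j(x)\geq\mu$, so we can mark at most $\mu$ further entries to ensure that $\ell_j$ is at least $\mu$ on the sum of $b$ and the marked entries. This sum now has degree at most $D+N\mu\leq c\mu$.

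Mark more entries until the degree is exactly $c\mu$, and call the resulting sum $y$. Then $\ell_j(y)\geq\mu$ for all $j$, including $j=i$, and so $y\in C'$. There are $\deg x-c\mu=g(x)$ unmarked entries, and all of them lie in $F_i$.
\end{proof}

\begin{theorem}\label{thm:completion}
There is a lattice polytope $Q\subset\R^D$ with IDP that has each of $F_1,\dots,F_N$ as a face.
\end{theorem}

\begin{proof}
The polytope $C'\cap\{\deg\leq1\}$ is rational. By Proposition~\ref{prop:dilate} there is an integer $J\geq1$ such that its dilate $B=C'\cap\{\deg\leq J\}$ is a lattice polytope with IDP. Define
\[
Q=\conv(F_1\cup\dots\cup F_N\cup B).
\]
The functional $\ell_i$ is nonnegative on $Q$, and the only point of $B$ at which it vanishes is $0$. Thus $\conv(F_i\cup\{0\})$ is a face of $Q$. The degree attains its maximum on this face exactly along $F_i$, so $F_i$ is a face of $Q$.

Let $x$ be a lattice point of $kQ$, and let $g=g(x)$. For some real $\lambda\in[0,k]$ we can write $x=x'+x''$ with $x'\in\lambda\conv(F_1\cup\dots\cup F_N)$ and $x''\in(k-\lambda)B$. Since $\deg x''\leq c\,\mu(x'')\leq c\,\mu(x)$, we have $g\leq\lambda\leq k$. It follows that
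\[
\deg x\leq\lambda+(k-\lambda)J\leq g+(k-g)J.
\]
By Lemma~\ref{lem:deal}, $x$ is the sum of $g$ lattice points of some $F_i$ and a lattice point $y\in C'$. Then $\deg y=\deg x-g\leq(k-g)J$, which means that $y\in(k-g)B$. So $y$ is a sum of $k-g$ lattice points of $B$, and $x$ is a sum of $k$ lattice points of $Q$.
\end{proof}

\begin{example}
Let $P$ be a Reeve tetrahedron of normalized volume greater than $1$, placed at degree $1$ in $\R^4$. It does not have IDP, but its four facets are unimodular triangles. Theorem~\ref{thm:completion} gives a $4$-dimensional polytope with IDP in which these triangles are faces.
\end{example}

\subsection{Polytopes with two relations}

\begin{definition}
A \Def{trap} of order $m\geq2$ is a finite set $\Gamma$, partitioned into nonempty sets $\{z\},X,Y,U,V$ with $|Y|=|X|+1$ and $|V|=|U|+m$. Its \Def{relations} are the vectors
\[
s=z+X-Y\qquad\text{and}\qquad r=mz+U-V
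\]
in $\Z^\Gamma$. A \Def{realization} of $\Gamma$ is a homomorphism $\varphi\colon\Z^\Gamma\to\Z^D$ with kernel $\Z s+\Z r$ and saturated image, such that $\deg\varphi(a)=1$ for all $a\in\Gamma$.
\end{definition}

A nonzero element of $\Z s+\Z r$ has at least three nonzero coordinates, so a realization is injective on $\Gamma$. Note also that $\Z^\Gamma/(\Z s+\Z r)$ is free of rank $|\Gamma|-2$.

\begin{proposition}\label{prop:trapIDP}
If $\varphi$ is a realization of a trap $\Gamma$, then $F=\conv\varphi(\Gamma)$ has IDP, and its set of lattice points is $\varphi(\Gamma)$.
\end{proposition}

\begin{proof}
Let $x$ be a lattice point of $kF$. Since the image is saturated, $x=\varphi(u)$ for some $u\in\Z^\Gamma$. Since $x\in kF$, there are real numbers $\alpha,\beta$ with $u+\alpha s+\beta r\geq0$. Replace $\alpha$ and $\beta$ by $\lceil\alpha\rceil$ and $\lceil\beta\rceil$. The coordinates indexed by $z$, $X$ and $U$ do not decrease. Those indexed by $Y$ and $V$ are rounded down, so they stay nonnegative. Hence $x$ is a sum of points of $\varphi(\Gamma)$, and the number of summands is $\deg x=k$. The case $k=1$ gives the second claim.
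\end{proof}

\section{Gr\"obner bases}

We first show that a trap forces a Gr\"obner basis element of large degree for certain term orders. We then give a family of traps that catches every term order, and realize the whole family in small dimension.

\subsection{The initial ideal of a trap}

\begin{proposition}\label{prop:trapGB}
Let $\varphi$ be a realization of a trap $\Gamma$ of order $m$, and suppose that $\conv\varphi(\Gamma)$ is a face of a lattice polytope $Q$. Identify $\Gamma$ with $\varphi(\Gamma)$. If a term order satisfies $r\succ ms\succ0$, then $\x^{U+mY}$ is a minimal generator of $\init_\prec(I_Q)$.
\end{proposition}

\begin{proof}
We have $(U+mY)-(V+mX)=r-ms\succ0$, so $\x^{U+mY}$ is not the smallest member of its fiber.

Let $\x^\nu$ be a proper divisor of $\x^{U+mY}$. By Proposition~\ref{prop:trapIDP} and the face condition, the exponent vectors in its fiber are the nonnegative vectors $\nu+\alpha s+\beta r$ with $\alpha,\beta\in\Z$. The coordinates in $X$ give $\alpha\geq0$, and those in $U$ and $V$ give $\beta\in\{-1,0\}$.

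Suppose $\beta=-1$. Then $\nu$ equals $1$ on all of $U$. The coordinate $z$ gives $\alpha\geq m$, so $\nu$ equals $m$ on all of $Y$. This is impossible for a proper divisor. Therefore $\beta=0$, and $\nu+\alpha s\succeq\nu$ because $s\succ0$. Thus $\x^\nu\notin\init_\prec(I_Q)$.
\end{proof}

\begin{example}
The smallest trap of order $2$ has toric ideal $(zx-y_1y_2,\ z^2u-v_1v_2v_3)$. If $r\succ2s\succ0$, then $uy_1^2y_2^2-v_1v_2v_3x^2$ is needed in the Gr\"obner basis. If instead $y_1y_2$ and $v_1v_2v_3$ are the leading monomials, then the two generators already form a Gr\"obner basis. So a single trap is easily avoided.
\end{example}

\subsection{An unavoidable family of traps}

The example of Ohsugi and Hibi~\cite{OH} rests on relations that no term order can orient favorably all at once. We use the same principle, together with a pigeonhole argument that makes $s$ small compared with $r$.

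Fix $m\geq2$, let $n=3m+4$, and write $[n]=\{1,\dots,n\}$. Let $E$ be the set of symbols
\[
z_u\ \ (u\in[n]),\qquad w_{ul}\ \ (u\in[n],\ l\in[m]),\qquad e_{uv}\ \ (u,v\in[n],\ u\neq v).
\]
Put $W_u=w_{u1}+\dots+w_{um}$. For $u\neq v$, define vectors in $\Z^E$ by
\[
s_{uv}=(z_u-W_u)-(z_v-W_v),\qquad q_{uv}=z_u+e_{uv}-z_v-e_{vu}.
\]

\begin{definition}
A \Def{choice} is a tuple $(i,j,a,b,K)$, where $K\subset[n]$ has $m$ elements, the indices $i,j,a,b$ lie in $[n]\setminus K$, $i\notin\{j,a,b\}$, and $a\neq b$. Its three \Def{pieces} are
\[
H_1=mz_i-\sum_{k\in K}e_{ki},\qquad H_2=z_a-z_b+\sum_{k\in K}(e_{ik}-z_k),\qquad H_3=W_b-W_a.
\]
\end{definition}

Each piece has coordinate sum zero, and
\begin{equation}\label{eq:pieces}
H_1+H_2+H_3=s_{ab}+\sum_{k\in K}q_{ik}.
\end{equation}

\begin{lemma}\label{lem:choice}
For every translation-invariant total order on $\Z^E$, there is a choice such that $H_1+H_2+H_3\succ ms_{ij}\succ0$.
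\end{lemma}

\begin{proof}
Order the indices $u\in[n]$ according to the vectors $z_u-W_u$. Let $a$ be the largest index and $b$ the smallest. For $u\neq b$, let $u'$ be the predecessor of $u$. The vectors $s_{uu'}$ are positive in the order, and their sum is $s_{ab}$. So at most $m$ of them satisfy $ms_{uu'}\succeq s_{ab}$. Hence the set
\[
T=\{u\in[n]\setminus\{a,b\}\mid ms_{uu'}\prec s_{ab}\}
\]
has at least $n-2-m=2m+2$ elements.

For distinct $u,v\in T$, exactly one of $q_{uv}$ and $q_{vu}=-q_{uv}$ is positive. By averaging, some $i\in T$ satisfies $q_{ik}\succ0$ for at least $m+1$ indices $k\in T$. Let $j=i'$, and let $K$ consist of $m$ of these indices, all different from $j$. Then $(i,j,a,b,K)$ is a choice, and~\eqref{eq:pieces} gives $H_1+H_2+H_3\succ s_{ab}\succ ms_{ij}\succ0$.
\end{proof}

Take three disjoint copies $E^t$ of $E$, indexed by $t\in\Z/3\Z$. A superscript $t$ will indicate the copy. Let $\Theta$ be the set of triples $\theta$ consisting of one choice in each copy. For each $\theta\in\Theta$, introduce six new symbols $p^\theta_{tt'}$, one for each ordered pair of distinct $t,t'\in\Z/3\Z$. Let $\Omega$ consist of $E^0\cup E^1\cup E^2$ and all of the new symbols. Using in each copy the choice given by $\theta$, define
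\[
s_{\theta,t}=s^t_{ij},\qquad
h_{\theta,t}=H_1^t+H_2^{t+1}+H_3^{t+2},\qquad
r_{\theta,t}=h_{\theta,t}+\sum_{t'\neq t}\bigl(p^\theta_{tt'}-p^\theta_{t't}\bigr).
\]
The new symbols cancel when we sum over $t$, so
\begin{equation}\label{eq:sum}
\sum_t r_{\theta,t}=\sum_t h_{\theta,t}=\sum_t\bigl(H_1^t+H_2^t+H_3^t\bigr).
\end{equation}

Let $\Gamma_{\theta,t}\subset\Omega$ be the union of the supports of $s_{\theta,t}$ and $r_{\theta,t}$. These supports meet only in $z_i^t$, and all other nonzero coefficients are $\pm1$. Thus $\Gamma_{\theta,t}$ is a trap of order $m$ with relations $s_{\theta,t}$ and $r_{\theta,t}$. Here $z=z_i^t$, $X=W_j^t$ and $Y=z_j^t+W_i^t$, and
\begin{equation}\label{eq:sizes}
|X|=m,\qquad |Y|=m+1,\qquad |U|=2m+3,\qquad |V|=3m+3.
\end{equation}
Every element of $\Omega$ lies in at least one of these traps.

\begin{proposition}\label{prop:unavoidable}
For every translation-invariant total order on $\Z^\Omega$, there are $\theta$ and $t$ with $r_{\theta,t}\succ ms_{\theta,t}\succ0$.
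\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:choice} in each copy to obtain $\theta$. Then each $s_{\theta,t}$ is positive, and $\sum_t(r_{\theta,t}-ms_{\theta,t})\succ0$ by~\eqref{eq:sum}. So one of the three summands is positive.
\end{proof}

\subsection{Realizing the family}

The number of traps is exponential in $m$. We now realize all of them as faces of one polytope whose dimension is linear in $m$.

Call a function $f\colon E^0\cup E^1\cup E^2\to\Q$ \Def{balanced} if it vanishes on all $s^t_{uv}$ and $q^t_{uv}$. Equivalently, within each copy,
\begin{equation}\label{eq:balanced}
f(z_u)-f(W_u)\text{ is independent of }u,\quad\text{and}\quad f(e_{uv})-f(z_v)=f(e_{vu})-f(z_u).
\end{equation}
By~\eqref{eq:pieces} and~\eqref{eq:sum}, a balanced function satisfies $\sum_tf(h_{\theta,t})=0$ for every $\theta$.

A function on $\Omega$ is \Def{admissible} if it is balanced and vanishes on every $r_{\theta,t}$. For a function $\kappa$ on the six ordered pairs $(t,t')$, put
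\[
\dv\kappa(t)=\sum_{t'\neq t}\bigl(\kappa(t,t')-\kappa(t',t)\bigr).
\]
An extension of a balanced function $f$ to $\Omega$ is admissible exactly when, for each $\theta$, its values on the symbols $p^\theta_{tt'}$ have divergence $-f(h_{\theta,t})$ at each $t$. Any three integers with sum zero form the divergence of an integer function. The functions with divergence zero, which we call \Def{circulations}, form a $4$-dimensional space containing the constants.

The first lemma supplies the coordinates that make each trap a face.

\begin{lemma}\label{lem:expose}
There is a $\Q$-vector space $\mathcal E$ of admissible functions such that $\dim\mathcal E\leq18m+33$, the constant function $1$ lies in $\mathcal E$, and for each $(\theta,t)$ some function in $\mathcal E$ is zero on $\Gamma_{\theta,t}$ and positive on the rest of $\Omega$.
\end{lemma}

\begin{proof}
In each copy, choose $2n+1$ parameters $\gamma,\alpha_u,\beta_u$ and set
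\[
f(w_{ul})=\beta_u,\qquad f(z_u)=\gamma+m\beta_u,\qquad f(e_{uv})=\alpha_u+\alpha_v+f(z_v).
\]
This function is balanced. Label the elements of $\Theta$ by distinct integers $[\theta]$, and extend $f$ by
\begin{equation}\label{eq:extend}
f(p^\theta_{tt'})=\tfrac16\bigl(f(h_{\theta,t'})-f(h_{\theta,t})\bigr)+\kappa(t,t')+\lambda_1[\theta]+\lambda_2[\theta]^2,
\end{equation}
where the circulation $\kappa$ and the numbers $\lambda_1,\lambda_2$ do not depend on $\theta$. The first term has divergence $-f(h_{\theta,t})$ and the others have divergence zero, so $f$ is admissible. It depends linearly on $3(2n+1)+6=18m+33$ parameters, and we let $\mathcal E$ be the space of these functions. The constant $1$ arises from $\gamma=1-m$, $\alpha_u=0$, $\beta_u=1$, $\kappa=1$ and $\lambda_1=\lambda_2=0$.

Now fix $(\theta,t)$. In each copy, let $(i,j,a,b,K)$ be the choice given by $\theta$. Put $\alpha^*_i=-1$, $\alpha^*_k=1$ for $k\in K$, and $\alpha^*_u=2$ for all other $u$. For $u\neq v$ we have $\alpha^*_u+\alpha^*_v\geq0$, with equality exactly when $\{u,v\}=\{i,k\}$ for some $k\in K$. Use the following parameters, where $k$ ranges over $K$.
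\[
\begin{array}{c|c|l|c|l}
\text{copy}&\gamma&\beta_u&\alpha_u&\text{zeros of }f\\\hline
t&0&0\text{ on }\{i,j\},\text{ otherwise }1&\alpha^*_u&z_i,\ z_j,\ w_{il},\ w_{jl},\ e_{ki}\\
t+1&-m&1\text{ on }K\cup\{a,b\},\text{ otherwise }2&\alpha^*_u&z_a,\ z_b,\ z_k,\ e_{ik}\\
t+2&1&0\text{ on }\{a,b\},\text{ otherwise }1&0&w_{al},\ w_{bl}
\end{array}
\]
Then $f$ is nonnegative on all three copies. Its zeros are the ones listed, because $j\notin K$ and $i\notin K\cup\{a,b\}$. These zeros are exactly the elements of $\Gamma_{\theta,t}$ in $E^0\cup E^1\cup E^2$. In particular $f(h_{\theta,t})=0$.

Let $\eta=f(h_{\theta,t+1})=-f(h_{\theta,t+2})$. We want the values
\[
f(p^\theta_{t+1,t+2})=|\eta|+1,\qquad f(p^\theta_{t+2,t+1})=|\eta|+1+\eta,
\]
and the value $0$ on the four symbols $p^\theta_{tt'}$ and $p^\theta_{t't}$ that lie in $\Gamma_{\theta,t}$. These six values have the required divergence, so they are obtained in~\eqref{eq:extend} with a suitable $\kappa$ and $\lambda_1=\lambda_2=0$.

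Finally, add the function that is zero on the three copies and equals $M([\theta']-[\theta])^2$ on the six symbols belonging to each $\theta'\in\Theta$. It lies in $\mathcal E$. For large $M$ the sum is positive on all symbols with $\theta'\neq\theta$, and its other values are unchanged.
\end{proof}

The next two lemmas supply the coordinates that give each trap the correct lattice. Let $\Lambda$ be the group of integer-valued admissible functions. Let $\Lambda_{\theta,t}$ be the group of integer-valued functions on $\Gamma_{\theta,t}$ that vanish on $s_{\theta,t}$ and $r_{\theta,t}$. By~\eqref{eq:sizes}, $\Lambda_{\theta,t}$ is free of rank $\rho=7m+6$.

\begin{lemma}\label{lem:onto}
Each restriction map $\Lambda\to\Lambda_{\theta,t}$ is surjective.
\end{lemma}

\begin{proof}
Let $f\in\Lambda_{\theta,t}$. The set $\Gamma_{\theta,t}$ contains all of $z_u,w_{u1},\dots,w_{um}$ only for $u\in\{i,j\}$ in copy $t$. For these two indices, $f(z_u)-f(W_u)$ has the same value because $f(s_{\theta,t})=0$. For every other index and copy, at least one of these symbols is free, so the first condition in~\eqref{eq:balanced} can be met with integer values. The set $\Gamma_{\theta,t}$ never contains both $e_{uv}$ and $e_{vu}$, so the second condition can be met as well.

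For $\theta'\neq\theta$, give the six symbols of $\theta'$ any integer values with the required divergence. For $\theta$ itself, $f(r_{\theta,t})=0$ already holds. Choose integer values on the two remaining symbols so that $f(r_{\theta,t+1})=0$. Then $f(r_{\theta,t+2})=0$ by~\eqref{eq:sum}.
\end{proof}

\begin{lemma}\label{lem:generate}
There are at most $41m+50$ functions in $\Lambda$ whose restrictions generate $\Lambda_{\theta,t}$ for every $(\theta,t)$.
\end{lemma}

\begin{proof}
There are at most $n^42^n\leq2^{3n}$ choices, so the number of pairs $(\theta,t)$ is at most $2^{9n+2}$.

First choose $\rho$ functions in $\Lambda$ whose restrictions are linearly independent in every $\Lambda_{\theta,t}$. This is possible by Lemma~\ref{lem:onto}, since we only need to avoid the zeros of finitely many nonzero polynomials. The restrictions generate subgroups of finite index. Let $\Pi$ be the finite set of primes dividing at least one of these indices.

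Fix $\pi\in\Pi$, and choose $k=\rho+9n+2$ elements of $\Lambda/\pi\Lambda$ independently and uniformly. By Lemma~\ref{lem:onto}, their images in $\Lambda_{\theta,t}/\pi\Lambda_{\theta,t}\cong\mathbb F_\pi^\rho$ are independent and uniform. This space has fewer than $\pi^\rho$ hyperplanes, so the images fail to span it with probability less than $\pi^{\rho-k}\leq2^{-(9n+2)}$. Hence some $k$ elements span for all $(\theta,t)$ simultaneously.

By the Chinese remainder theorem, there are $k$ functions in $\Lambda$ that do this for all $\pi\in\Pi$. Together with the first $\rho$ functions, they generate a subgroup of each $\Lambda_{\theta,t}$ whose index is finite and has no prime divisor. The number of functions used is $2\rho+9n+2=41m+50$.
\end{proof}

\begin{proposition}\label{prop:realize}
For some $D\leq59m+83$ there is a map $\varphi\colon\Omega\to\Z^D$ with the following properties.
\begin{enumerate}
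\item[(a)] It restricts to a realization of each trap $\Gamma_{\theta,t}$.
\item[(b)] Each $F_{\theta,t}=\conv\varphi(\Gamma_{\theta,t})$ is a face of $P=\conv\varphi(\Omega)$.
\item[(c)] It is injective.
\end{enumerate}
\end{proposition}

\begin{proof}
As coordinates of $\varphi$, take an integer-valued basis of $\mathcal E$ whose first element is the constant $1$, followed by the functions of Lemma~\ref{lem:generate}. Then every point of $\varphi(\Omega)$ has degree $1$.

The coordinates are admissible, so $\varphi$ induces a map $\Z^{\Gamma_{\theta,t}}/(\Z s_{\theta,t}+\Z r_{\theta,t})\to\Z^D$. The source is free, with dual $\Lambda_{\theta,t}$, and the dual map is surjective by Lemma~\ref{lem:generate}. So the induced map has a left inverse. It is therefore injective with saturated image, which proves (a).

Part (b) follows from Lemma~\ref{lem:expose}. For (c), take two elements of $\Omega$ and a trap containing the first. If the trap contains the second, their images differ by (a). Otherwise the function from Lemma~\ref{lem:expose} separates them.
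\end{proof}

We can now answer Question~\ref{q:degree}.

\begin{theorem}\label{thm:main}
Let $m\geq2$ and $d\geq59m+83$. There is a $d$-dimensional lattice polytope $Q$ with IDP such that, for every term order, $\init_\prec(I_Q)$ has a minimal generator of degree $m^2+3m+3$.
\end{theorem}

\begin{proof}
Take $\varphi$ and $P$ from Proposition~\ref{prop:realize}. The faces $F_{\theta,t}$ have IDP by Proposition~\ref{prop:trapIDP}. Theorem~\ref{thm:completion} gives a polytope with IDP, of dimension at most $D\leq d$, that has all of them as faces. Taking lattice pyramids, we obtain such a polytope $Q$ of dimension exactly $d$.

Each element of $\Omega$ lies in a trap and $\varphi$ is injective, so $\Omega$ is identified with a set of lattice points of $Q$. Any term order therefore induces a translation-invariant total order on $\Z^\Omega$. By Proposition~\ref{prop:unavoidable}, some trap satisfies $r_{\theta,t}\succ ms_{\theta,t}\succ0$. Proposition~\ref{prop:trapGB} and~\eqref{eq:sizes} now give a minimal generator of degree
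\[
|U|+m|Y|=2m+3+m(m+1)=m^2+3m+3.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:degree}
For every $d\geq5000$, there is a $d$-dimensional lattice polytope $Q$ with IDP such that every Gr\"obner basis of $I_Q$ has an element of degree greater than $d^2/3600$. In particular, $I_Q$ has no Gr\"obner basis in degrees at most $d+1$.
\end{corollary}

\begin{proof}
Let $m=\lfloor d/60\rfloor\geq83$. Then $59m+83\leq60m\leq d$, so Theorem~\ref{thm:main} applies. Moreover $m^2+3m+3>(m+1)^2>d^2/3600>d+1$.
\end{proof}

\section{Cohen--Macaulay initial ideals}

A positive answer to Question~\ref{q:CM} for a given polytope implies a positive answer to Question~\ref{q:degree} for that polytope. We recall the standard argument.

\begin{proposition}\label{prop:CM}
Let $Q$ be a $d$-dimensional lattice polytope with IDP. If $S/\init_\prec(I_Q)$ is Cohen--Macaulay, then $\init_\prec(I_Q)$ is generated in degree at most $d+1$.
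\end{proposition}

\begin{proof}
Since $Q$ has IDP, the Hilbert series of $S/I_Q$ is the Ehrhart series $h^\ast(\tau)/(1-\tau)^{d+1}$ of $Q$, where $h^\ast$ has degree at most $d$. The ring $S/\init_\prec(I_Q)$ has the same Hilbert series. We may assume that $\Bbbk$ is infinite. If this ring is Cohen--Macaulay, then it has a regular sequence of $d+1$ linear forms, and passing to the quotient by these forms preserves the graded Betti numbers. The quotient has Hilbert series $h^\ast(\tau)$, so it vanishes in degree $d+1$. Its defining ideal therefore has no minimal generator of degree greater than $d+1$, and neither does $\init_\prec(I_Q)$.
\end{proof}

\begin{corollary}\label{cor:CM}
For every $d\geq5000$, there is a $d$-dimensional lattice polytope $Q$ such that $S/I_Q$ is normal, but $S/\init_\prec(I_Q)$ is not Cohen--Macaulay for any term order.
\end{corollary}

\begin{proof}
Combine Corollary~\ref{cor:degree} and Proposition~\ref{prop:CM}.
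\end{proof}

\section{Conclusion}

We have shown that IDP implies neither the existence of a Cohen--Macaulay initial ideal nor a subquadratic bound, in terms of the dimension, on the degree of the best Gr\"obner basis. Theorem~\ref{thm:completion} is what makes the construction manageable: IDP has to be checked only on a few simple faces, and the way these faces overlap is otherwise unrestricted. The theorem should also be useful for other properties that pass from a polytope to its faces.

Several questions remain. We have not tried to optimize the constants, and the smallest dimension of a counterexample is probably far below ours. We do not know whether the degree of the best Gr\"obner basis is bounded by any function of the dimension. Our argument also does not decide whether every normal toric ideal has an initial ideal without embedded primes, a weaker property studied in~\cite{HT}. Finally, it says nothing about smooth polytopes.

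\end{document}
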